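# The Torelli group of S²×S² # S²×S² is infinitely generated

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the smooth Torelli group of $\#_n(S^2\times S^2)$ surjects onto $\mathbb Z^\infty$ for every even $n\ge2$. The surjection vanishes on diffeomorphisms supported in a ball. No exotic smooth structure is used. Instead we obtain the standard manifold by surgery on one essential circle in a symplectic manifold.

## 1. Introduction

Let $X$ be a closed, simply connected, smooth 4-manifold. Its Torelli group $\mathcal T(X)$ consists of the smooth isotopy classes of orientation-preserving diffeomorphisms acting trivially on homology. These diffeomorphisms are topologically isotopic to the identity [Qu], so the nontrivial elements of $\mathcal T(X)$ are exotic. We ask how small $X$ can be when $\mathcal T(X)$ is infinitely generated, and what happens for the basic manifolds $\#_n(S^2\times S^2)$.

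**Previous results.** Ruberman [R] found the first exotic diffeomorphisms and the first infinitely generated Torelli groups, on manifolds with $b^+\ge4$. Qiu [Q1] found an element of infinite order for $2\mathbb{CP}^2\#10\overline{\mathbb{CP}}{}^2$. Baraglia and Tomlin [BT] showed that $\mathcal T(2\mathbb{CP}^2\#k\overline{\mathbb{CP}}{}^2)$ surjects onto $\mathbb Z^\infty=\bigoplus_{\mathbb N}\mathbb Z$ for $k\ge10$. To my knowledge, $b_2=12$ was the smallest value for which infinite generation had been established.

For $\#_n(S^2\times S^2)$, the usual construction [BK] starts from an exotic $\#_{n-1}(S^2\times S^2)$ with a nonzero Seiberg–Witten invariant. The smallest such manifolds known have $n-1=3$ [B2], so this construction does not reach $n=2$.

Kang, Park and Taniguchi [KPT] recently announced exotic diffeomorphisms of $S^4$. The classes found here cannot come from $S^4$, whatever its mapping class group is, by the last assertion of the following theorem.

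**Theorem A.** *Let $X$ be $\#_n(S^2\times S^2)$ with $n\ge2$ even, or $2\mathbb{CP}^2\#k\overline{\mathbb{CP}}{}^2$ with $3\le k\le9$. There is a surjective homomorphism $\mathcal T(X)\to\mathbb Z^\infty$ that vanishes on every diffeomorphism supported in a 4-ball.*

This lowers $b_2$ from $12$ to $4$ and settles all even $n$. We make no claim for odd $n$ or for $k\le2$.

**Corollary B.** *Each such $X$ contains infinitely many 2-spheres that are topologically isotopic to a standard $S^2\times\mathrm{pt}$, and equivalent to it by diffeomorphisms, but pairwise not smoothly isotopic. The space of positive scalar curvature metrics on $X$ has infinitely many components.*

**Method.** Wakamaki [Wk] relates an exotic $\mathbb{CP}^2\#8\overline{\mathbb{CP}}{}^2$ to the standard one by exchanging a dot and a zero in a Kirby diagram. Surgery on one circle therefore makes his manifold standard. We apply this idea to a circle that normally generates a fundamental group, so the starting manifold need not be simply connected.

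**Theorem C.** *For every even $n\ge2$ there are a closed spin symplectic 4-manifold $Z$ with $H_1(Z)=0$ and a circle $\gamma\subset Z$, isotopic to its reverse, such that spin surgery on $\gamma$ gives $\#_n(S^2\times S^2)$.*

Reversing $\gamma$ induces a diffeomorphism of the surgered manifold. We show that its one-parameter Seiberg–Witten invariant equals the ordinary invariant of $Z$ modulo 2.

The manifold $Z$ is a modification of those in [A, FPS]; see [B1] for a description of the latter by surface bundles.

## 2. Two surgery lemmas

For a framed circle $\gamma\subset X$, let $X_\gamma$ be the result of replacing $S^1\times B^3$ by $D^2\times S^2$. We use the same notation for several circles. The following facts are standard [GS].

- Homotopic collections of circles are isotopic. Sliding one surgery circle over another does not change the result.
- Surgery on a null-homotopic circle adds an $S^2$-bundle over $S^2$ as a connected summand.
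- A spin structure extends over the trace of the surgery for exactly one of the two framings, the *spin framing*.

Consider a product of surfaces $F\times B$, a cooriented simple closed curve $c\subset B$, and a diffeomorphism $h$ of $F$. *Twisting by $h$ across $c$* means cutting along $F\times c$ and regluing so that a curve $x\subset F$, transported across $c$, becomes $h(x)$. Only $\operatorname{supp}(h)\times c$ is affected.

For a Dehn twist $h=t_a$, this operation is the product of the circle $c$ with a $\pm1$ Dehn surgery on $a\subset F\times[-1,1]$. It is realized by a 5-dimensional round handle. This consists of a 2-handle along $a\times\mathrm{pt}$ with the non-product framing, followed by a 3-handle along the sphere obtained by compressing $a\times c$.

**Lemma 2.1** (cf. [Mo, BS]). *Let $X'$ be obtained from $X$ by twisting by $t_a$ across $c$. Let $\gamma=a\times\mathrm{pt}$ lie next to $a\times c$ and have the non-product framing. Then $X_\gamma\cong X'_\gamma$.*

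*Proof.* The level between the two handles is $X_\gamma$. Turned upside down, the round handle realizes the inverse twist, so this level is also $X'_\gamma$. ∎

Let $a\subset T^2$ be an essential simple curve. *Zero surgery along $a$* on an embedded $T^2\times D^2$ replaces it by $D^2\times T^2$ so that $a\times\{1\}$ bounds a disk.

**Lemma 2.2** (cf. [G]). *Let $M$ be a closed spin 4-manifold. Suppose it contains the union $X_0$ of $T^2\times D^2$ and a 2-handle attached along $a\times\{1\}$ with the product framing. If $M\setminus X_0$ is simply connected, then zero surgery along $a$ does not change the diffeomorphism type of $M$.*

*Proof.* The usual diagram of $T^2\times D^2$ is the Borromean rings, with two dotted components and one 0-framed component. The extra handle is a 0-framed meridian of a dotted circle. Thus $X_0\cong(S^1\times B^3)\natural(S^2\times D^2)$, and surgery on a sphere turns it into $\natural_2(S^1\times B^3)$.

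After zero surgery, $X_0$ becomes $(S^2\times D^2)\cup(D^2\times T_0)$, where $T_0$ is a punctured torus. Surgery on $S^2\times0$ turns this into $D^2\times T_0\cong\natural_2(S^1\times B^3)$.

Every diffeomorphism of the boundary of $\natural_2(S^1\times B^3)$ extends over it [LP]. Hence $M$ and the new manifold $M'$ are both circle surgeries on a single manifold $M_0$. This manifold is simply connected, since it is obtained from $M\setminus\operatorname{int}X_0$ by adding 3- and 4-handles.

The spin structure on $\partial(T^2\times D^2)$ extends over the product-framed handle along $a$, and hence over $D^2\times T^2$. So $M'$ is spin too, and $M\cong M_0\#(S^2\times S^2)\cong M'$. ∎

We also record a calculation. If $a,b$ meet once in a punctured torus, then $\psi=t_at_b$ acts on suitable based representatives by $a\mapsto b^{-1}$ and $b\mapsto ba$. Therefore
$$a^{-1}\psi(a)=a^{-1}b^{-1}\quad\text{and}\quad b^{-1}\psi(b)=a\quad\text{form a free basis.}\tag{1}$$
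Moreover, $\psi^3$ takes each of the curves $a,b$ to its reverse, up to isotopy.

## 3. The symplectic manifold

Let $\Sigma$ have genus two, and let $v_0,\dots,v_4$ be a standard chain of curves on it: consecutive curves meet once and the other pairs are disjoint. Write $t_i=t_{v_i}$. The curves $v_0,v_2,v_4$ bound a pair of pants $P$. Let $v_0'$ be a parallel copy of $v_0$ outside $P$. Put
$$h_1=t_1t_2,\qquad h_2=t_2t_3t_4 .$$
Up to isotopy and orientation,
$$h_1(v_1)=v_2,\qquad h_2(v_2)=v_3,\qquad h_2(v_3)=v_4.\tag{2}$$

Let $\Sigma'$ have genus $1+n/2$, and choose disjoint punctured tori $B_1,\dots,B_{1+n/2}$ in it. Let $c_j,d_j\subset B_j$ meet once, and put $\psi_j=t_{c_j}t_{d_j}$.

Define $Z$ by twisting $\Sigma\times\Sigma'$ as follows:

1. by $h_1$ across $c_1$;
2. by $h_2$ across $c_j$, for each $j\ge2$;
3. by $\psi_1$ across $v_4$;
4. by $\prod_{j\ge2}\psi_j$ across $v_0'$.

In the last two operations the factors exchange roles. The affected regions are pairwise disjoint, because $\operatorname{supp}h_1$ misses $v_4$ and $\operatorname{supp}h_2$ misses $v_0'$.

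A curve in $\Sigma$ can still be transported along a path in $\Sigma'$, provided it avoids $v_4$ over $B_1$ and avoids $v_0'$ over the other $B_j$. Let $\gamma=v_2\times\mathrm{pt}$, with the point off all the $c_j$. Its isotopy class and product framing do not depend on this point.

**Lemma 3.1.** *The manifold $Z$ is symplectic and spin, and $H_1(Z)=0$. The circle $\gamma$ normally generates $\pi_1(Z)$, is isotopic to its reverse, and has the non-product framing as its spin framing.*

*Proof.* Choose all the Dehn twists to preserve area. The product symplectic form then descends to $Z$.

Choose spin structures on the factors whose quadratic forms equal $1$ on $v_1,\dots,v_4$ and on all $c_j,d_j$. All our twists preserve them. Each regluing map is supported in a subsurface with connected complement, so it has a spin lift equal to the identity on that complement. The product spin structure therefore descends. It is non-bounding along $v_2$, so the spin framing of $\gamma$ is the non-product one.

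By (2), each of $v_1,\dots,v_4$ is freely homotopic to $\gamma^{\pm1}$. Killing $\gamma$ therefore kills the image of $\pi_1(\Sigma)$.

Cut the part of $Z$ over $B_j$ along $v_4\times B_1$ if $j=1$, and along $v_0'\times B_j$ otherwise. The result is a bundle over $B_j$ with connected fiber. Regluing adds one generator, represented by a loop in $\Sigma$. Modulo $\pi_1(\Sigma)$, the fundamental group of this part is thus $\pi_1(B_j)$ with the relations $y=\psi_j(y)$. This group is trivial by (1). Van Kampen's theorem now shows that $\gamma$ normally generates $\pi_1(Z)$.

Let $U\subset Z$ be the bundle over an annular neighborhood of $d_1$ whose fiber is a regular neighborhood of $v_1\cup v_2$. Place $\gamma$ in $U$. By (1), $h_1-1$ is invertible on the first homology of the fiber. Hence $U$ has the homology of a circle, and $\gamma$ is null-homologous in $U$. It follows that $H_1(Z)=0$. Finally, transporting $\gamma$ three times around $d_1$ reverses it. ∎

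Let $M=Z_\gamma$, using the spin framing. It is simply connected and spin.

## 4. Proof of Theorem C

We must show that $M\cong\#_n(S^2\times S^2)$.

### 4.1. A framed disk

Let $c_1'$ be a parallel copy of $c_1$ on its incoming side. Put $T=v_0\times c_1'$, with its product neighborhood. This torus misses all the twisting regions.

Choose a simple closed curve $\ell\subset B_2$ that crosses $c_2$ exactly twice, both times positively. Choose an embedded arc $\alpha$ from a point $p\in\ell$ to $c_1'$. We require that it miss all the $c_j$ and meet $\ell\cup c_1'$ only at its endpoints.

Transport $v_2\times p$ once around $\ell$, staying in a neighborhood of $v_2\cup v_3\cup v_4$ in the fiber. By (2), we can arrange to end at $v_4\times p$. Since $\ell$ is simple, the trace is an embedded annulus $\mathcal A$. After rounding corners,
$$Q=(v_0\times\alpha)\cup(P\times p)\cup\mathcal A$$
is an embedded surface with $Q\cap T=\partial Q$. It need not be orientable.

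The surface $Q$ has a nowhere-zero normal field that is tangent to $c_1'$ along $\partial Q$. On the two annuli, take the normals to $\alpha$ and $\ell$ in $\Sigma'$. These give a map $\partial P\to T_p\Sigma'\setminus0$ that is constant on each component, so it extends over $P$. The relative normal Euler number of $Q$ is therefore zero.

Isotope $\gamma$ to a core circle of $\mathcal A$. Choose spin-framed coordinates $S^1\times B^3$ around it in which $Q$ is $S^1$ times the $e_1$-axis. This is possible because one full rotation of the $e_2e_3$-plane changes the framing class. In $M$, replace this annulus in $Q$ by the disks $D^2\times\{\pm e_1\}$. The result is an embedded disk $\Delta$.

The field $e_2$ is a nowhere-zero normal field on the removed annulus and on both new disks. So $\Delta$ also has relative normal Euler number zero. A neighborhood of $T\cup\Delta$ is thus a copy of $X_0$ from Lemma 2.2, with $a=v_0$.

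### 4.2. Its complement is simply connected

Let $c_1''$ be a further parallel copy of $c_1$ that meets $\alpha$ once, and choose $b\in c_1''\setminus\alpha$. Choose a loop $d\subset B_1$ based at $b$ that misses $\alpha$ and crosses first $c_1'$ and then $c_1$, once each. We work in $M\setminus(T\cup\Delta)$.

1. The curve $v_0\times b$ is null-homotopic, using a parallel copy of $\Delta$.

2. Transport a parallel copy of $v_0$ around $d$. The trace misses $T\cup\Delta$, so $h_1(v_0)=t_1(v_0)$ is null-homotopic too. The curves $v_0$ and $t_1(v_0)$ normally generate the fundamental group of a neighborhood of $v_0\cup v_1$. Hence $v_1\times b$ is null-homotopic.

3. The torus $v_1\times c_1''$ misses $T$ and meets $\Delta$ transversely once. A meridian of $\Delta$ is therefore the commutator of $v_1$ and $c_1''$, which is trivial by step 2. Thus $\pi_1(M\setminus(T\cup\Delta))=\pi_1(M\setminus T)$.

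4. Transport $v_1$ around $d$. The trace is an annulus from $v_1\times b$ to $v_2\times b$ that meets $T$ transversely once. Its first end is null-homotopic. Its second end is homotopic in $M\setminus T$ to a push-off of $\gamma$, which bounds a disk in the surgery region. So a meridian of $T$ is trivial, and $\pi_1(M\setminus T)=\pi_1(M)=1$.

By Lemma 2.2, zero surgery on $T$ along $v_0$ does not change $M$.

After this surgery, use Lemma 2.1 to remove every factor $t_2$ from the twisting maps. This is allowed because $t_2$ is applied first in $h_1$ and last in $h_2$, and $v_2$ misses $v_0$. So $\gamma$ can be moved next to each of these twists with its framing unchanged. We obtain
$$M\cong Z^\flat_\gamma,\tag{3}$$
where $Z^\flat$ is described as follows.

Let $\Sigma_-$ be a regular neighborhood of $v_0\cup v_1$ containing $v_0'$. Let $\Sigma_+\supset v_3\cup v_4$ be the complementary punctured torus.

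- In $\Sigma_-\times\Sigma'$, twist by $\prod_{j\ge2}\psi_j$ across $v_0'$, do zero surgery on $T$, and twist by $t_1$ across $c_1$.
- In $\Sigma_+\times\Sigma'$, twist by $\psi_1$ across $v_4$, and by $t_3t_4$ across each $c_j$ with $j\ge2$.

### 4.3. Identifying $Z^\flat$

Let $\psi$ be a diffeomorphism of a closed surface $F$ that fixes a neighborhood of a point $o$. Write its mapping torus as $N=(I\times F)\cup(I'\times F)$, for complementary arcs $I,I'$ of the base circle. For an arc $J\subset S^1$, put
$$E_\psi=(S^1\times N)\setminus\operatorname{int}(J\times I\times F).$$
This is an $F$-bundle over a punctured torus. Its section through $o$ contains a circle $s$ in the $S^1$ direction and a circle $m$ in the mapping torus direction. We push them apart.

Let $F_0\subset F$ be a connected subsurface built from a 0-handle containing $o$ and 1-handles representing loops $y_i$. Put $N_0=(I\times F)\cup(I'\times F_0)$. Let $V$ be $D^2\times N_0$ with a 2-handle attached along $m\subset\partial D^2\times N_0$, with either framing.

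Relative to $D^2\times I\times F=D^3\times F$, the 5-manifold $V$ has one 1-handle, one 2-handle for each $y_i$, and the 2-handle along $m$. The last of these cancels the 1-handle. Hence, relative to $J\times I\times F$,
$$V\cong(D^3\times F)\cup\{\text{2-handles along }y_i^{-1}\psi(y_i)\}.\tag{4}$$
Replacing $\psi$ by $\psi^{-1}$ would not affect what follows.

**Lemma 4.1.** *Let $F$ be a torus and $\psi=t_at_b$, where $a,b$ meet once. For any framings on $s,m$, there are framings on $a,b$ such that $(E_\psi)_{s,m}\cong(D^2\times F)_{a,b}$ relative to the boundary.*

*Proof.* First suppose that $s$ has the product framing. Let $F_0$ be the complement of a small disk. Then $\partial(D^2\times N_0)=(S^1\times N)_s$, so $\partial V=(S^1\times N)_{s,m}$. The claim follows from (4), (1) and a handle slide.

We reduce the other framing to this case. The manifold $N$ is the flat mapping torus of a rotation through $\pi/3$. Its suspension flow, run for time six, is a circle action with $m$ as an orbit. The flow acts on frames by parallel transport. Either spin lift of a rotation through $\pi/3$ has sixth power $-1$, so this circle action does not lift to any spin structure on $N$.

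Choose a degree-one map $\beta:S^1\to S^1$ with $\beta|_J=1$, and set
$$\tau(\theta,x)=(\theta,\beta(\theta)\cdot x).$$
Then $\tau$ restricts to a diffeomorphism of $E_\psi$ fixing the boundary. It sends $(s,m)$ to $(sm^6,m)$ up to homotopy. Because the action does not lift, $\tau$ changes every spin structure on $S^1\times N$ along $s$.

The circles $s,m$ form a basis of $H_1(S^1\times N)$, so the given framings are the spin framings for some spin structure. Apply $\tau$, and then slide the first circle six times over the second. We recover $(s,m)$, with the spin framings of the transformed spin structure. The framing of $s$ has changed, as required. ∎

**Lemma 4.2.** *The part of $Z^\flat$ coming from $\Sigma_-\times\Sigma'$ is diffeomorphic, relative to the boundary, to $D^2\times\Sigma'$ surgered along the circles $c_j,d_j$ with $j\ge2$.*

*Proof.* Take $F=\Sigma'$, $\psi=\prod_{j\ge2}\psi_j$ and $o\in c_1$. The first twist produces $E_\psi$, with $s$ in the direction of $v_0$ and $m=v_1\times o$.

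Let $F_0$ be the complement of a thin annulus around $c_1'$. Its 1-handles can be taken to represent $c_1$ and the $c_j,d_j$ with $j\ge2$. Zero surgery on $T$ turns $S^1\times N$ into
$$(S^1\times N_0)\cup(D^2\times\partial N_0)=\partial(D^2\times N_0).$$

The twist by $t_1$ across $c_1$ attaches a round handle along $m\times c_1$. Its 2-handle gives $V$. The attaching sphere of its 3-handle meets the belt sphere of the 2-handle belonging to $c_1$ exactly once, since $c_1$ runs once over the corresponding 1-handle of $F_0$.

Cancel this pair. The remaining handles are those in (4) for $c_j,d_j$ with $j\ge2$. Apply (1) in each $B_j$. ∎

Let $\widehat\Sigma_+$ be the torus obtained by capping $\Sigma_+$. By Lemma 4.2, $Z^\flat$ is obtained from $\widehat\Sigma_+\times\Sigma'$ by the remaining twists and by surgeries on $c_j,d_j$ for $j\ge2$.

Apply Lemma 4.1 over each such $B_j$, with fiber $\widehat\Sigma_+$ and monodromy $t_3t_4$. This replaces $B_j$ by a disk and introduces surgeries on a copy of the pair $v_3,v_4$. Thus $Z^\flat$ is $S^1$ times the mapping torus of $\psi_1$ on a torus, surgered along $n/2$ copies of $(s,m)=(v_4,v_3)$.

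By Lemma 4.1 again, the first pair of surgeries gives $(S^2\times T^2)_{a,b}$. This bounds $D^3\times T^2$ with both 1-handles cancelled, so it is an $S^2$-bundle over $S^2$. The other $n-2$ circles are then null-homotopic, and so is $\gamma$.

By (3), $M$ is a connected sum of $n$ such bundles. Since $M$ is spin, it is $\#_n(S^2\times S^2)$. This proves Theorem C. ∎

## 5. The reflection and its invariant

### 5.1. The diffeomorphism

Extend the isotopy reversing $\gamma$ to an isotopy of $Z$ supported in $U$. Near $\gamma$, its final map can be arranged to be $(\theta,x)\mapsto(-\theta,R_\theta x)$, with $R_\theta\in O(3)\setminus SO(3)$. The map preserves the spin structure, so the loop $R_\theta$ is null-homotopic. We may take it to be a constant reflection $R$. Extending by $(z,x)\mapsto(\bar z,Rx)$ on $D^2\times S^2$ gives a diffeomorphism $r$ of $M$.

Let $G=0\times S^2$. Cap off a surface bounded by $\gamma$ in $U$ to get a closed surface $\Gamma\subset M$ that meets $D^2\times S^2$ in one disk. The classes of $G$ and $\Gamma$ span a hyperbolic plane $H$.

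Since $H^2(U)=0$, every class in $H_2(Z)$ is represented outside $U$. Therefore $H_2(M)=H_2(Z)\oplus H$, and $r$ fixes the first summand. As $r_*G=-G$, we get
$$r_*=1\oplus(-1).\tag{5}$$

The same construction works after blowing up $Z$ outside $U$. It also works for a small circle in a 4-ball, framed so that surgery adds $S^2\times S^2$.

### 5.2. The invariants

Let $X$ be closed with $H_1(X)=0$, and identify spin$^c$ structures with characteristic classes $\kappa$. Assume $\kappa^2>0$. The Seiberg–Witten equations
$$D_A\varphi=0,\qquad F_A^+=q(\varphi)+i\eta$$
have formal dimension $\dim(\kappa)=(\kappa^2-2\chi-3\sigma)/4$.

Call a metric and perturbation $(g,\eta)$ *small* if $\|\eta\|_{L^2}^2<4\pi^2\kappa^2$. Small parameters form a contractible space invariant under diffeomorphisms. They admit no reducible solutions, because
$$\|F_A^+\|^2-\|F_A^-\|^2=4\pi^2\kappa^2.\tag{6}$$

If $\dim(\kappa)=0$, counting solutions for a generic small parameter defines $SW(X,\kappa)$. It vanishes if $X$ has a metric of positive scalar curvature. By Taubes [T], it is $\pm1$ for the canonical class $K$ of a symplectic form $\omega$, provided $b^+>1$ or $K\cdot[\omega]>0$.

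If $\dim(\kappa)=-1$ and $f^*\kappa=\kappa$, count solutions over a generic path of small parameters from $(g,\eta)$ to $f^*(g,\eta)$. This is Ruberman's invariant $\Phi_\kappa(f)$ [R, BK], in the chamber used in [Q1]. Cobordism and concatenation of paths show that it is an isotopy invariant and a homomorphism to $\mathbb Z/2$. On $\mathcal T(X)$, the signed count lifts it to a homomorphism to $\mathbb Z$.

**Proposition 5.1.** *Let $Z$ be a closed 4-manifold with $H_1(Z)=0$, and let $\kappa$ satisfy $\kappa^2>0$ and $\dim(\kappa)=0$. Let $M=Z_\gamma$ and $r$ be as in any of the cases of §5.1, and extend $\kappa$ by zero on $H$. Then*
$$\Phi_\kappa(r)\equiv SW(Z,\kappa)\pmod2.$$

For a trivial circle and $b^+(Z)>1$, this is a case of the formula in [BK]. Closely related surgery formulas are in [Q2]. We prove the version we need, using the standard Fredholm and transversality theory on cylindrical ends [LM; N, Chapter 4].

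*Proof.* Let $W$ be the exterior of $\gamma$, and give $Y=\partial W=S^1\times S^2$ its standard metric. The caps $\Omega_Z=S^1\times B^3$ and $\Omega_M=D^2\times S^2$ carry positive scalar curvature metrics that are products near $Y$. Choose the second to be $r$-invariant.

On $W$, choose a path of small parameters $(g_u,\eta_u)$, $0\le u\le1$, from $(g_0,\eta_0)$ to $r^*(g_0,\eta_0)$. Near $Y$, take $g_u$ to be the fixed product metric and $\eta_u=0$. For $X=Z$ or $M$, put
$$X_L=W\cup([0,L]\times Y)\cup\Omega_X.$$
Let $W^+$ and $\Omega_X^+$ be the pieces with infinite cylinders attached. Extend the neck coordinate $t$ by $0$ on $W$ and by $L$ on the cap. Below, $C$ and $\varepsilon$ denote positive constants independent of $L$ and $u$.

**Step 1: decay.** We claim that all solutions on $X_L$, and all finite-energy solutions on $W^+$, satisfy
$$|\varphi|+|F_A|\le Ce^{-\varepsilon t}.\tag{7}$$

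The Weitzenböck formula bounds $|\varphi|$ uniformly. Outside $W$ it gives $d^*d|\varphi|^2\le-C^{-1}|\varphi|^2$. The maximum principle then gives exponential decay of $\varphi$, and hence of $F_A^+$. By (6), $\|F_A\|_{L^2}$ is uniformly bounded.

Outside $W$ we can write $F_A=da$. On each slice, $|\int_Ya\wedge da|\le C\|da\|^2_{L^2(Y)}$. For $\mathcal E(\tau)=\int_{t\ge\tau}|F_A|^2$, Stokes' theorem therefore gives
$$\mathcal E(\tau)\le Ce^{-\varepsilon\tau}-C\mathcal E'(\tau).$$
So $\mathcal E$ decays exponentially, and elliptic regularity gives (7), together with its analogue for derivatives.

Outside $W$, each solution is thus gauge equivalent to a flat reducible plus an error $O(e^{-\varepsilon t})$. The moduli spaces on $W^+$ are compact. As $L\to\infty$, solutions on $X_L$ subconverge to solutions on $W^+$, with no loss of energy on the neck.

**Step 2: a parity count.** Let $\mathcal M=\bigcup_u\mathcal M_u$ be the parametrized finite-energy moduli space on $W^+$. It has no reducibles, since (6) still holds.

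The possible limits form the circle of flat connections on $Y$. This circle is Morse–Bott, because the Dirac operators along it are invertible. With the limit free to vary, $\mathcal M_u$ has formal dimension
$$\tfrac14(\kappa^2-\sigma(W))-1-b^+(W)=0.$$
For generic choices, $\mathcal M$ is a compact 1-manifold whose boundary is the regular finite set $\mathcal M_0\sqcup\mathcal M_1$. We may also assume that the limit map, and its restriction to the boundary, are transverse to a prescribed point.

Extend $\Gamma\cap W$ cylindrically to $\Gamma^+\subset W^+$, and define
$$\lambda:\mathcal M\to\mathbb R,\qquad\lambda(A,\varphi)=\frac i{2\pi}\int_{\Gamma^+}F_A.$$
By Stokes' theorem, $\lambda/2$ modulo $\mathbb Z$ is the coordinate of the limiting flat connection. So we may assume that $0$ is a regular value of $\lambda$ and is not attained on $\partial\mathcal M$.

Pullback by $r$ is a bijection $\mathcal M_0\to\mathcal M_1$. By (5), it changes the sign of $\lambda$. Hence exactly $\#\mathcal M_0$ points of $\partial\mathcal M$ have $\lambda>0$. The compact 1-manifold $\{\lambda\ge0\}$ has an even number of boundary points, so
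$$\#\lambda^{-1}(0)\equiv\#\mathcal M_0\pmod2.\tag{8}$$

**Step 3: gluing.** We show that, for large $L$:

- the solutions on $Z_L$ with $u=0$ are regular and correspond bijectively to $\mathcal M_0$;
- the parametrized solutions on $M_L$ are regular and correspond bijectively to $\lambda^{-1}(0)$.

Together with (8), this proves the proposition.

Every flat connection on $Y$ extends flatly over $\Omega_Z$. A limit extends flatly over $\Omega_M$, producing the class $\kappa$ with $\kappa\cdot\Gamma=0$, exactly when $\lambda=0$. Cutting off a point $x$ of the relevant finite set therefore gives an approximate solution $x_L$ on $X_L$, with error $O(e^{-\varepsilon L})$.

Conversely, (7) lets us cut off a solution on $X_L$ to get an approximate solution on $W^+$ with exponentially small error. When $X=M$, its value of $\lambda$ is exponentially small too. By compactness and the regularity in Step 2, every solution on $X_L$ is then within $O(e^{-\varepsilon L})$ of some $x_L$, modulo gauge and after decreasing $\varepsilon$.

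It remains to find exactly one solution near each $x_L$. For a variation $(a,\xi)$ of the connection and spinor, fix the gauge by
$$d^*a=0,\qquad\operatorname{Im}\int_W\langle\xi,\varphi\rangle=0.$$
Putting a nearby configuration in this gauge costs a factor at most polynomial in $L$.

Let $\mathcal D_L$ be the linearized equations together with these two conditions. Regard $d^*a$ as a function of mean zero, and include the variation of $u$ when $X=M$. Then $\mathcal D_L$ has index zero in both cases.

Fix a small $\delta>0$. Use the weight $e^{\delta t}$ for $M$ and $e^{-\delta t}$ for $Z$. The limiting operators on $W^+$ and $\Omega_X^+$ are Fredholm on the weighted spaces [LM]. We check that they are injective.

*On $W^+$.* For $M$, a kernel element decays, so it is tangent to $\mathcal M$ and annihilated by $d\lambda$. For $Z$, it is bounded, so it is tangent to $\mathcal M_0$. In either case regularity makes it an infinitesimal gauge transformation. This is given by a harmonic function with bounded differential. The function has zero flux through the single end, so it is constant. The second gauge condition makes it zero.

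*On $\Omega_X^+$.* Positive scalar curvature kills the spinor component. The 1-form satisfies $d^+a=d^*a=0$ and is asymptotically constant, so Stokes' theorem gives $da=0$. It is exact: for $M$ because $H^1(\Omega_M)=0$, and for $Z$ because it decays. Its primitive is harmonic, hence constant as before.

Patching the two resulting estimates, using cutoffs with derivative $O(1/L)$, gives a uniform lower bound for $\mathcal D_L$ in the weighted norms. Since its index is zero, $\mathcal D_L$ is invertible. In unweighted Sobolev norms its inverse is bounded by $Ce^{\delta L}$.

Take $\delta<\varepsilon/4$. The inverse function theorem gives exactly one solution within distance $C^{-1}e^{-\delta L}$ of $x_L$, and this solution is regular. This establishes both bijections. ∎

## 6. Proofs of Theorem A and Corollary B

**A nonzero invariant.** For $X=\#_n(S^2\times S^2)$, take $Z$ from Theorem C. For $X=2\mathbb{CP}^2\#k\overline{\mathbb{CP}}{}^2$, take the manifold for $n=2$ and make $k-2$ small symplectic blow-ups outside $U$. In both cases $Z_\gamma\cong X$.

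Let $\kappa$ be the canonical class of $Z$. Its square $2\chi+3\sigma$ is $4n$ or $10-k$, and so is positive.

When $n=2$, the surfaces $\Sigma\times\mathrm{pt}$ and $\mathrm{pt}\times\Sigma'$ can be chosen to miss all the twisting regions. They are symplectic and form a hyperbolic basis of $H_2$ before the blow-ups. By adjunction, the canonical class is dual to twice their sum. Thus $\kappa\cdot[\omega]>0$, also after small blow-ups. In all cases Taubes' theorem and Proposition 5.1 give
$$\Phi_\kappa(r)\equiv1\pmod 2.$$

Write $X=Z_0\#(S^2\times S^2)$, where $Z_0$ is a connected sum of copies of $S^2\times S^2$ and $\overline{\mathbb{CP}}{}^2$. The indefinite forms of $Z$ and $Z_0$ have the same rank, signature and parity, so they are isomorphic. Since $Z_0$ is simply connected and indefinite, Wall's theorem [Wa] realizes every isometry of $H_2(X)$ by a diffeomorphism. We may therefore choose $Z_\gamma\cong X$ so that $H$ corresponds to the last summand.

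The construction of §5.1, applied to a small circle in $Z_0$, gives a diffeomorphism $r_0$ of $X$ with the same action (5). The manifold $Z_0$ has positive scalar curvature, so Proposition 5.1 gives $\Phi_\kappa(r_0)\equiv0$. Hence
$$f=r_0^{-1}r\in\mathcal T(X),\qquad\text{and }\Phi_\kappa(f)\in\mathbb Z\text{ is odd.}$$

**Infinite rank.** Let $\mathcal K$ be the set of characteristic classes with the same square as $\kappa$. Along a fixed path of parameters, the Weitzenböck formula and (6) bound $\|F_A\|$ independently of the class in $\mathcal K$. Only finitely many of these classes can therefore have solutions. We obtain a homomorphism
$$\Phi:\mathcal T(X)\longrightarrow\bigoplus_{\mathcal K}\mathbb Z.$$

Since $\kappa^2>0$, some factor sphere $a$ of an $S^2\times S^2$ summand has $\kappa\cdot a\ne0$. Let $b$ be a factor sphere of another such summand. The powers of the isometry
$$x\mapsto x+(x\cdot a)b-(x\cdot b)a$$
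move $\kappa$ through infinitely many classes.

Conjugating $f$ by diffeomorphisms realizing these powers shows that infinitely many coordinates of $\Phi$ are nonzero. The image of $\Phi$ is thus a subgroup of infinite rank in a countable free abelian group. It is isomorphic to $\mathbb Z^\infty$.

**A vanishing statement.** Suppose $f'\in\mathcal T(X)$ preserves, up to isotopy, an embedded sphere $S$ of square zero. We claim that $\Phi_{\kappa'}(f')=0$ for every $\kappa'\in\mathcal K$ with $\kappa'\cdot S\ne0$. The argument is the neck-stretching of [KM].

The group $\mathrm{Diff}^+(S^2)$ is connected and $\pi_2(SO(2))=0$. So we may assume that $f'$ is the identity on $S\times D^2$. Insert a neck $[0,L]\times S^1\times S^2$ there to get a metric $g$. The linear path from $g$ to $f'^*g$ keeps this neck fixed.

For an unperturbed solution along this path, the Weitzenböck formula bounds $\|F_A^+\|$ by a multiple of the $L^2$ norm of the negative part of the scalar curvature. By (6), $\|F_A\|$ is bounded independently of $L$. But $\kappa'\cdot S\ne0$ forces $\|F_A\|^2\ge C^{-1}L$. So there are no solutions for large $L$, which proves the claim.

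The classes of embedded square-zero spheres span $H_2(X;\mathbb Q)$, and each such sphere can be isotoped off a given ball. Hence $\Phi$ vanishes on diffeomorphisms supported in a ball. This proves Theorem A. ∎

**Proof of Corollary B.** Let $S$ be a standard factor sphere with $\kappa\cdot S\ne0$. The spheres $f^j(S)$, for $j\in\mathbb Z$, are topologically isotopic. If $f^i(S)$ and $f^j(S)$ are smoothly isotopic, the vanishing statement gives $(i-j)\Phi_\kappa(f)=0$. Thus $i=j$.

Now let $g$ have positive scalar curvature. A path of such metrics from $(f^i)^*g$ to $(f^j)^*g$ carries no solutions. Again $(i-j)\Phi_\kappa(f)=0$, so $i=j$. ∎
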